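# The main conjecture implies the trivial zero conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a critical ordinary $p$-adic representation of the Galois group of a number field. Under a condition on the residual image, we deduce Greenberg's leading term formula at a trivial zero of any order from either divisibility in the cyclotomic main conjecture for the twists of $V$ by characters of $p$-power order. Neither an equivariant main conjecture nor the vanishing of a $\mu$-invariant is assumed.

**Table of contents**

- §0. Introduction
- §1. Preliminaries
- §2. Auxiliary characters
- §3. Functions of three variables
- §4. Trivial zeros

## §0. Introduction

**0.1. Trivial zeros.** In this paper we show that two conjectures of Greenberg, usually treated as independent, are related by an implication.

Let $M$ be a critical motive which is ordinary at $p$, with $p$-adic realization $V$. Coates and Perrin-Riou [CPR] predict a $p$-adic $L$-function $L_p(M,s)$ whose value at $s=0$ is the product of $L(M,0)/\Omega$ and an Euler-like factor. Suppose that $e$ terms of this factor vanish, and write $\mathcal E^+$ for the product of the others. The *trivial zero conjecture* [Gr2] asserts that
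$$
L_p(M,s)=\mathcal L(V)\,\mathcal E^+\,\frac{L(M,0)}{\Omega}\,s^e+O(s^{e+1}), \tag{1}
$$
where $\mathcal L(V)$ is defined by Galois cohomology. The *main conjecture* [Gr1] asserts that $L_p(M,s)$ generates the characteristic ideal of a Selmer group.

**0.2. Earlier work.** The formula (1) contains the conjectures of Gross [Gro] and of Mazur–Tate–Teitelbaum [MTT]. It has been proved family by family, using the automorphic construction of each $p$-adic $L$-function. We mention [GS] for elliptic curves, [Sp] for Hilbert modular forms, [DDP] and [DKV] for totally odd characters, and [Da], [LR], [BGW] for symmetric squares and related motives.

The $\mathcal L$-invariant is also known to occur in the leading term of the characteristic power series ([FG], [Gr2], [Ben]). However, that series is defined only up to a unit. So the main conjecture for $V$ and the Bloch–Kato formula give (1) only up to a $p$-adic unit.

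For Dirichlet motives, Bullach, Burns, Daoud and Seo [BBDS] obtain exact formulas at trivial zeros by passing to auxiliary abelian extensions. Their input is an inclusion of Fitting ideals over integral group rings. This is the closest earlier work that we know. Here we treat general $V$, and we use the main conjecture only one character at a time.

**0.3. The main result.** Fix an odd prime $p$, a number field $F$, and a finite extension $E/\mathbb Q_p$ with ring of integers $O$, uniformizer $\varpi$ and residue field $k$. Let $S$ be a finite set of places containing those above $p\infty$, large enough that the $S$-class number of $F$ is prime to $p$. Let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$.

For a place $v$, let $G_v$ be a decomposition group. If $v$ is finite, let $\sigma_v$ be the arithmetic Frobenius, and let $\operatorname{ord}_v:G_v\to\mathbb Z_p$ be the unramified character with $\operatorname{ord}_v(\sigma_v)=1$. Write $\chi$ for the cyclotomic character, and $\log\chi=c\,t$, where $t:G_S\to\mathbb Z_p$ is surjective and $c\in p\mathbb Z_p$.

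Let $T$ be a free $O$-module of finite rank with a continuous action of $G_S$. For each $v\mid p$ fix a $G_v$-stable $O$-direct summand $T_v^+$, and put $T_v^-=T/T_v^+$. Set $V=T\otimes E$, $V_v^\pm=T_v^\pm\otimes E$, $\overline T=T\otimes k$ and
$$
W=\bigoplus_{v\mid p}H^0(F_v,V_v^-),\qquad e_v=\dim H^0(F_v,V_v^-),\qquad e=\dim W .
$$
We assume the following conditions throughout.

**C1)** $\sum_{v\mid p}[F_v:\mathbb Q_p]\dim V_v^-=[F:\mathbb Q]\dim V-\sum_{v\mid\infty}\dim V^{G_v}$.

**C2)** Some $\tau\in G_S$ with $\chi(\tau)=1$ has no eigenvalue $1$ on $\overline T$.

**C3)** The representation $\overline T$ is absolutely irreducible.

**C4)** The following map is injective:
$$
H^1(G_S,V)\oplus W\longrightarrow\bigoplus_{v\mid p}H^1(F_v,V_v^-),\qquad (b,w)\mapsto(\operatorname{loc}_v b+w_v\cup\operatorname{ord}_v)_v .
$$

Condition C1 expresses criticality. Condition C4 says that the $S$-imprimitive Greenberg Selmer group of $V$ vanishes, and that Frobenius is semisimple at $1$ on the inertia invariants of each $V_v^-$. It is the condition under which $\mathcal L(V)$ is defined (Section 1.2).

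Call a prime $\mathfrak q\notin S$ *admissible* if $N\mathfrak q\equiv1\pmod p$ and $\sigma_{\mathfrak q}$ has no eigenvalue $1$ on $\overline T$. For a finite set $Q$ of admissible primes, let $\Delta_Q$ be the Galois group of the maximal abelian $p$-extension of $F$ which is unramified outside $Q$ and totally split at the places of $S$ not above $p$. It is a finite group. Put $\Lambda=O[[z]]$ and $\Lambda_Q=\Lambda[\Delta_Q]$.

**Definition.** A *system of $p$-adic $L$-functions* consists of elements $L\in\Lambda$ and $\theta\in O$ and, for each $Q$, of elements $L_Q\in\Lambda_Q$ and $\theta_Q\in O[\Delta_Q]$ such that:

i) $L_Q|_{z=0}=\prod_{v\mid p}(1-\sigma_v^{-1})^{e_v}\,\theta_Q$;

ii) for some $u_Q\in\Lambda^\times$, the augmentation of $\Delta_Q$ sends $L_Q$ to $u_QL$ and $\theta_Q$ to $u_Q(0)\,\theta$.

We set $L_p(s)=L(\exp(cs)-1)$.

For a motive, $\theta$ stands for $\mathcal E^+L(M,0)/\Omega$. The element $\theta_Q$ packages the same quantities for the twists by characters of $\Delta_Q$, and $u_Q$ is the product of the Euler factors at $Q$. Thus the definition records the expected integrality and interpolation properties of twisted $L$-values. The Stickelberger elements of [DR] and the modular elements of [MT] are the standard examples.

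For a character $\rho$ of $\Delta_Q$, let the Galois group act on $\Lambda_\rho=O[\rho][[z]]$ by $g\mapsto\rho(g)(1+z)^{t(g)}$. Let $\mathfrak c_\rho\subset\Lambda_\rho$ be the characteristic ideal of $H^2$ of the Selmer complex of $T\otimes\Lambda_\rho$ (Section 1.1), taken to be zero if this module is not torsion. Up to Euler factors at the places of $S$ not above $p$, this is the ideal in the main conjecture (see [Ne, Chapter 9]). We say that $\rho$ is *non-exceptional* if $\rho(\sigma_v)\ne1$ for all $v\mid p$.

**Theorem.** *Assume C1–C4, and let a system of $p$-adic $L$-functions be given. Suppose that one of the following holds:*

*a) $\rho(L_Q)\in\mathfrak c_\rho\,\Lambda_\rho[1/p]$ for all $Q$ and all non-exceptional $\rho$;*

*b) $\mathfrak c_\rho\subset\rho(L_Q)\,\Lambda_\rho$ for all $Q$ and all non-exceptional $\rho$.*

*Then*
$$
L_p(s)=\mathcal L(V)\,\theta\,s^e+O(s^{e+1}). \tag{2}
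$$

**Remarks.** 1) Hypothesis a) is the divisibility that Euler systems give, and it is needed only up to an arbitrary power of $p$ depending on $\rho$. Hypothesis b) is the divisibility that Eisenstein congruences give. Neither is required for the trivial character. The bound $\operatorname{ord}_{s=0}L_p(s)\geqslant e$ is part of the conclusion, and $\mathcal L(V)$ is allowed to vanish.

2) The theorem is an implication, and the main conjecture remains open in general. Condition C2 is also a real restriction. It excludes the untwisted adjoint representation of a modular form, on which every element has the eigenvalue $1$.

3) At a Steinberg place the vanishing factor is usually written $1-\sigma_v$. Passing to $1-\sigma_v^{-1}$ changes the sign of $\theta$. Accordingly, our $\mathcal L(V)$ for a Tate curve over $\mathbb Q_p$ is $-\log_pq/\operatorname{ord}_pq$. If the trivial zeros come from crystalline quotients $E(1)$ of $V_v^+$, one applies the theorem to $V^*(1)$.

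**0.4. Totally odd characters.** For a totally odd character of a totally real field, a) is a theorem of Wiles [Wi]. Hence his theorem already implies the Gross–Stark formula of [DKV] in any rank, as soon as the reduction of the character is not a power of the mod $p$ cyclotomic character (Corollary 4.2.1).

**0.5. The plan of the paper.** As in [GS], we deform the $p$-adic $L$-function so that the vanishing Euler factor becomes a non-zero function. Our deformation uses tamely ramified characters and the limit procedure of Taylor and Wiles [TW]. Such "horizontal" variables also appear in [KN]. We need two of them: the first moves the Euler factor, and the second removes the $\mu$-invariant.

In §1 we recall Selmer complexes and prove a divisibility criterion. In §2 we construct the auxiliary characters. In §3 we pass to the limit, and in §4 we prove the theorem.

## §1. Preliminaries

**1.1. Selmer complexes** (see [Ne]). Let $Q$ be a finite set of admissible primes. Let $B$ be a complete noetherian local $O$-algebra with residue field $k$, equipped with a continuous character $G_{S\cup Q}\to1+\mathfrak m_B$. Define
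$$
C(B)=\operatorname{Cone}\Bigl(\mathbf R\Gamma(G_{S\cup Q},T\otimes B)\longrightarrow\bigoplus_{v\mid p}\mathbf R\Gamma(F_v,T_v^-\otimes B)\Bigr)[-1].
$$
This is a perfect complex of $B$-modules, and its formation commutes with derived base change [FK, Proposition 1.6.5].

For admissible $\mathfrak q$, the operator $\sigma_{\mathfrak q}-1$ is invertible on all Tate twists of $\overline T$. Hence
$$
\mathbf R\Gamma(F_{\mathfrak q},T\otimes B)=0. \tag{3}
$$
By the localization sequence, for the same reason, $C(B)$ does not change when $Q$ is enlarged.

We let $g$ act on $\Lambda$ by $(1+z)^{t(g)}$ and on $\Lambda_Q$ by $[g](1+z)^{t(g)}$.

**Proposition 1.1.1.** *There are an integer $r$ and matrices $M_0\in M_r(\Lambda)$ and $M_Q\in M_r(\Lambda_Q)$ such that*
$$
C(\Lambda)\simeq[\Lambda^r\xrightarrow{M_0}\Lambda^r],\qquad C(\Lambda_Q)\simeq[\Lambda_Q^r\xrightarrow{M_Q}\Lambda_Q^r]
$$
*in degrees $1$ and $2$, and such that the second presentation reduces to the first under augmentation. Moreover $\mathfrak c_\rho=(\rho(\det M_Q))$.*

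*Proof.* By C2 we have $H^0(F,\overline T)=H^0(F,\overline T^*(1))=0$. The first equality gives $H^0(C(k))=0$. The second gives $H^3(C(k))=0$, by the Poitou–Tate sequence. By C1 and the Euler characteristic formulas, $H^1(C(k))$ and $H^2(C(k))$ have the same dimension $r$.

So the minimal free complexes representing $C(\Lambda)$ and $C(\Lambda_Q)$ have the stated shape. Minimal complexes are unique up to isomorphism, and bases lift along $\Lambda_Q\to\Lambda$. This gives the compatibility. Finally, $H^2(C(\Lambda_\rho))$ is the cokernel of $\rho(M_Q)$. ∎

**1.2. The $\mathcal L$-invariant** (see [Gr2]). Put $C(E)=C(O)\otimes E$. There is an exact sequence
$$
0\to W\to H^1(C(E))\to H^1(G_S,V)\to\bigoplus_{v\mid p}H^1(F_v,V_v^-)\xrightarrow{\ \partial\ }H^2(C(E)).
$$
By C4 we have $H^1(C(E))=W$, and therefore $\dim H^2(C(E))=e$. Define two maps $W\to H^2(C(E))$ by
$$
i_f(w)=\partial\bigl((w_v\cup\operatorname{ord}_v)_v\bigr),\qquad i_c(w)=\partial\bigl((w_v\cup\log\chi)_v\bigr).
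$$
By C4 again, $i_f$ is injective, hence bijective.

**Definition.** $\mathcal L(V)=\det(i_f^{-1}\circ i_c\mid W)$.

In other words, $w'=i_f^{-1}i_c(w)$ is the unique vector for which $(w_v\cup\log\chi-w'_v\cup\operatorname{ord}_v)_v$ comes from a global class. This is Greenberg's definition, with the sign fixed as in Remark 3.

**1.3. A divisibility criterion.** Put $R=O[[x,y,z]]$. A bar denotes reduction modulo the maximal ideal of the coefficient ring. For $A\in R$ and $\zeta,\xi\in\mu_{p^\infty}$, write
$$
A_{\zeta,\xi}=A(\zeta-1,\xi-1,z)\in O[\zeta,\xi][[z]].
$$
Here and below, rings such as $O[\zeta,\xi]$ and $O[\rho]$ denote the rings of integers of the corresponding fields.

Let $\mathcal O$ be the $\varpi$-adic completion of $O[[y]][1/y]$. It is a complete discrete valuation ring with residue field $k((y))$. The following lemma is a variant of familiar specialization arguments (compare [Oc]).

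**Lemma 1.3.1.** *Let $A,B\in R$ with $\overline A(0,y,z)\neq0$. Suppose that for infinitely many $\zeta$ and all $\xi$, the series $A_{\zeta,\xi}$ either is zero or divides $B_{\zeta,\xi}$ in $O[\zeta,\xi][[z]][1/p]$. Then $A$ divides $B$ in $\mathcal O[[x,z]]$.*

*Proof.* 1) Fix such a $\zeta$. Put $O'=O[\zeta]$, $\mathcal O'=\mathcal O\otimes_OO'$, $f=A(\zeta-1,y,z)$ and $g=B(\zeta-1,y,z)$. We show that $f$ divides $g$ in $\mathcal O'[[z]]$.

We may assume $g\ne0$. Write $f=hf_1$ and $g=hg_1$ with $f_1,g_1$ coprime in the factorial ring $O'[[y,z]]$. The quotient by $(f_1,g_1)$ has dimension at most $1$. So $f_1$ and $g_1$ have only finitely many common zeros in the open unit bidisc over $\overline{\mathbb Q}_p$.

Since $\overline f\neq0$, we have $\overline h\ne0$ and $\overline f_1\ne0$. Write $f_1=\sum_if_{1,i}(y)z^i$ and choose $i$ with $\overline f_{1,i}\ne0$. Suppose that $\overline f_{1,0}=0$. As the order of $\xi$ grows, the valuation of $f_{1,i}(\xi-1)$ tends to $0$, while that of $f_{1,0}(\xi-1)$ stays bounded away from $0$.

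Thus, for $\xi$ of large order, $f_1(\xi-1,z)$ is non-zero and has a zero in the open unit disc. Also $h(\xi-1,z)\ne0$. By hypothesis, this zero is a zero of $g_1(\xi-1,z)$. We obtain infinitely many common zeros, a contradiction. Hence $\overline f_{1,0}\ne0$, and $f_1$ is a unit of $\mathcal O'[[z]]$.

2) The image of $A$ in $k((y))[[z]]$ has finite order, say $\lambda$. Weierstrass division over $\mathcal O[[x]]$ gives $B=qA+P$, where $P\in\mathcal O[[x]][z]$ has degree less than $\lambda$. By 1) and the uniqueness of division over $\mathcal O'$, the coefficients of $P$ vanish at $x=\zeta-1$ for infinitely many $\zeta$. So $P=0$. ∎

## §2. Auxiliary characters

**2.1. Tame characters.** Let $H\subset G_S$ be the kernel of $\chi$, and let $H_0\subset H$ be the open subgroup acting trivially on $\overline T$. Fix a compatible system $(\zeta_{p^n})$ of primitive roots of unity. Let $U$ be the group of $S$-units of $F$. Define a homomorphism $\kappa:H\to\operatorname{Hom}(U,\mathbb Z_p)$ by
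$$
\sigma(u^{1/p^n})=\zeta_{p^n}^{\kappa(\sigma)(u)}u^{1/p^n}.
$$
Since $H^1(G_S/H,\mathbb Q_p(1))=0$, the Kummer map $U\otimes\mathbb Q_p\to\operatorname{Hom}(H,\mathbb Q_p)$ is injective. Therefore $\kappa(H_0)$ is open. Writing $\operatorname{val}_v$ for the normalized valuation at $v$, we may fix a positive integer $a$ and an element $h_0\in H_0$ such that
$$
\kappa(h_0)=-a\sum_{v\mid p}\operatorname{val}_v . \tag{4}
$$

Whenever we prescribe the Frobenius of a prime, we also fix a place of $\overline F$ above it.

**Lemma 2.1.1.** *Let $h\in H_0$ and $b\in\mathbb Z$ satisfy $\kappa(h)=-b\sum_{v\mid p}\operatorname{val}_v$. Let $\mathfrak q\ne\mathfrak q'$ be primes outside $S$ whose Frobenius elements agree with $\tau h$ and $\tau$, respectively, on $F(\overline T,\mu_{p^n},U^{1/p^n})$.*

*Then $\mathfrak q$ and $\mathfrak q'$ are admissible, and there is a character $\varphi:\Delta_{\{\mathfrak q,\mathfrak q'\}}\to\mathbb Z/p^n$ with the following properties:*

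*i) $\varphi(\sigma_v)=b$ for all $v\mid p$;*

*ii) on the units at $\mathfrak q$, the character $\varphi$ is given by $\zeta_{p^n}^{\varphi(u)}\equiv u^{(N\mathfrak q-1)/p^n}$, and on the units at $\mathfrak q'$ it is minus the analogous map.*

*Proof.* Admissibility follows from C2. Define a character of $\prod_{v\in S}F_v^\times\times\prod_{v\notin S}O_{F_v}^\times$ by $b\operatorname{val}_v$ at $v\mid p$, by ii) at $\mathfrak q$ and $\mathfrak q'$, and by zero elsewhere. Its restriction to $U$ is
$$
b\sum_{v\mid p}\operatorname{val}_v+\kappa(\tau h)-\kappa(\tau)=0 .
$$
The $S$-class number is prime to $p$, so this character extends to the idele class group. Class field theory gives $\varphi$. ∎

**2.2. Selmer groups modulo $p$.**

**2.2.1. Notation.** Put $\mathbf A=\Lambda/\varpi=k[[z]]$ and $\mathbf K=k((z))$. Let
$$
\mathbf T=T\otimes\mathbf A,\qquad \mathbf T_v^\pm=T_v^\pm\otimes\mathbf A,
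$$
with the Galois action twisted by $(1+z)^t$. Let $\mathbf A(1)=\mathbf A\otimes\mu_p$, with the action on $\mu_p$ only. Write $(\cdot)^D=\operatorname{Hom}_{\mathbf A}(\cdot,\mathbf A(1))$, and $\langle\,,\rangle$ for the pairing between $\mathbf T$ and $\mathbf T^D$.

Let $\mathrm{Sel}\subset H^1(G_S,\mathbf T)$ consist of the classes which vanish in $H^1(F_v,\mathbf T_v^-)$ for all $v\mid p$. Let $\mathrm{Sel}^D\subset H^1(G_S,\mathbf T^D)$ consist of the classes which vanish in $H^1(F_v,(\mathbf T_v^+)^D)$ for $v\mid p$ and in $H^1(F_v,\mathbf T^D)$ for the other $v\in S$.

No finite place splits completely in the cyclotomic $\mathbb Z_p$-extension. Hence these modules have no local invariants at finite places. So $\mathrm{Sel}=H^1(C(\mathbf A))=\ker\overline M_0$, which is free of some rank $m$. The module $H^2(C(\mathbf A))$ also has rank $m$. By global duality [Ne, Theorem 6.3.4], so does $\mathrm{Sel}^D$.

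Choose cocycles $b_1,\dots,b_m$ representing a basis of $\mathrm{Sel}$, and cocycles $b'_1,\dots,b'_m$ representing linearly independent elements of $\mathrm{Sel}^D$. The local conditions are orthogonal, so $b_i\cup b_j'$ is locally trivial at $S$. By the assumption on the class number, $H^2(G_S,\mu_p)$ injects into the sum of the local groups. Hence there are continuous cochains $\omega_{ij}:G_S\to\mathbf A(1)$ with
$$
d\omega_{ij}=b_i\cup b'_j .
$$
We identify $\mathbf A(1)$ with $\mathbf A$ using $\zeta_p$. For $g,h\in H$ we then have
$$
\omega_{ij}(gh)=\omega_{ij}(g)+\omega_{ij}(h)-\langle b_i(g),g\,b'_j(h)\rangle . \tag{5}
$$

**Lemma 2.2.2.** *There is $\nu\in[H_0,H_0]$ such that $\det(\omega_{ij}(\nu))\neq0$.*

*Proof.* If $m=0$, take $\nu=1$. Otherwise choose $\gamma\in G_S$ which acts trivially on $\overline T$ and $\mu_p$ and has $t(\gamma)\ne0$. It is central in $G_S/H_0$. It acts on $\mathbf T$ by $u=(1+z)^{t(\gamma)}$ and on $\mathbf T^D$ by $u^{-1}$, and $u$ is transcendental over $k$.

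By Sah's lemma, $u-1$ kills $H^1(G_S/H_0,\mathbf T)$ and $H^1(G_S/H_0,\mathbf T^D)$. So no non-trivial linear combination of the $b_i$, or of the $b'_j$, vanishes on $H_0$.

By C3, the representations $\mathbf T_{\mathbf K}$ and $\mathbf T^D_{\mathbf K}$ are absolutely irreducible. They are not isomorphic, because $u\ne u^{-1}$. The vectors
$$
\bigl((b_i(g))_i,(b'_j(g))_j\bigr),\qquad g\in H_0,
$$
span a subrepresentation of $\mathbf T_{\mathbf K}^m\oplus(\mathbf T^D_{\mathbf K})^m$. It is not killed by any non-zero equivariant map to $\mathbf T_{\mathbf K}$ or $\mathbf T^D_{\mathbf K}$. Therefore it is the whole space.

On $H_0$ the $b_i$ and $b'_j$ are homomorphisms. By (5), $\omega_{ij}$ is additive on $[H_0,H_0]$, and
$$
\omega_{ij}([g,h])=\langle b_i(h),b'_j(g)\rangle-\langle b_i(g),b'_j(h)\rangle\qquad(g,h\in H_0). \tag{6}
$$
Let $\mathcal B\subset M_m(\mathbf A)$ be the additive group of the matrices $(\omega_{ij}(\nu))$ with $\nu\in[H_0,H_0]$. The right side of (6) is bilinear in the vectors attached to $g$ and $h$. So the $\mathbf K$-span of $\mathcal B$ contains all matrices of rank one, and equals $M_m(\mathbf K)$.

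Replacing $g$ by $(\gamma g\gamma^{-1})(\gamma^{-1}g\gamma)$ multiplies (6) by $u+u^{-1}$. Thus $\mathcal B$ is a module over the infinite ring $\mathbb F_p[u+u^{-1}]$. It is therefore Zariski dense in $M_m(\mathbf K)$, and contains a matrix of non-zero determinant. ∎

Fix such a $\nu$, and note that $\kappa(\nu)=0$. For each $n\geqslant1$ choose an open normal subgroup $N_n\subset G_S$ which fixes $F(\overline T,\mu_{p^n},U^{1/p^n})$ and acts trivially on $\mathbf T/z^n$. We also require that all $b_i$, $b'_j$ and $\omega_{ij}$ be constant modulo $z^n$ on the cosets of $N_n$.

**Proposition 2.2.3.** *Let $\mathfrak q\ne\mathfrak q'$ have Frobenius elements $\tau\nu$ and $\tau$ modulo $N_n$. Let $\varphi$ be given by Lemma 2.1.1 with $h=\nu$ and $b=0$. For $N\leqslant n$, let $g$ act on $B=k[y,z]/(y^2,z^N)$ by $(1+y)^{\varphi(g)}(1+z)^{t(g)}$.*

*If the class of $\sum_i\lambda_ib_i$ modulo $z^N$ lifts to $H^1(C(B))$, then*
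$$
\sum_i\lambda_i\,\omega_{ij}(\nu)\equiv0\pmod{z^N}\qquad\text{for all }j.
$$

*Proof.* We work modulo $(\varpi,z^N)$. Fix $j$, and put $\beta=\sum\lambda_ib_i$, $\beta'=b'_j$ and $\omega=\sum\lambda_i\omega_{ij}$. The lift gives a cocycle $\beta+y\beta_1$, where $d\beta_1=-\varphi\cup\beta$. Consequently
$$
\alpha=\beta_1\cup\beta'-\varphi\cup\omega
$$
is a $2$-cocycle with values in $\mathbf A(1)/z^N$. The sum of its local invariants is zero. We compute them.

Outside $S\cup\{\mathfrak q,\mathfrak q'\}$ the cocycle is unramified. At $v\in S$ the character $\varphi$ vanishes on $G_v$, so $\beta_1$ is a cocycle there and $\alpha=\beta_1\cup\beta'$. If $v\mid p$, the class of $\beta_1$ comes from $\mathbf T_v^+/z^N$, and it pairs trivially with $\beta'$. If $v\nmid p$, the class of $\beta'$ is trivial. So only $\mathfrak q$ and $\mathfrak q'$ contribute.

Put $\sigma=\sigma_{\mathfrak q}$. On $G_{\mathfrak q}$ we have $\beta=d\mu$ with $\mu=(\sigma-1)^{-1}\beta(\sigma)$. Hence
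$$
\alpha=(\beta_1-\varphi\cup\mu)\cup\beta'-\varphi\cup(\omega-\mu\cup\beta').
$$
Both expressions in parentheses are cocycles. The first is a coboundary by (3). The second is unramified, and its value at $\sigma$ is
$$
P(\sigma)=\omega(\sigma)-\langle(\sigma-1)^{-1}\beta(\sigma),\beta'(\sigma)\rangle .
$$
An unramified class in $H^1(F_{\mathfrak q},\mu_p)$ is the Kummer class of a unit. So Lemma 2.1.1 ii) gives $\operatorname{inv}_{\mathfrak q}\alpha=\pm P(\tau\nu)$, with a universal sign. In the same way $\operatorname{inv}_{\mathfrak q'}\alpha=\mp P(\tau)$.

Finally, $\nu$ acts trivially on $\mathbf T$, and $\beta(\nu)=\beta'(\nu)=0$. By (5), $P(\tau\nu)-P(\tau)=\omega(\nu)$. Thus $\omega(\nu)=0$. ∎

## §3. Functions of three variables

**3.1. Passage to the limit.**

**3.1.1. Finite level.** For each $n$, use the Chebotarev theorem to choose a set $Q_n$ of four primes outside $S$ whose Frobenius elements modulo $N_n$ are $\tau h_0$, $\tau$, $\tau\nu$ and $\tau$. Apply Lemma 2.1.1 to the first two primes, using (4), and to the last two. We obtain characters $\psi_n,\varphi_n:\Delta_{Q_n}\to\mathbb Z/p^n$ with
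$$
\psi_n(\sigma_v)=a,\qquad\varphi_n(\sigma_v)=0\qquad(v\mid p).
$$
Put $J_n=((1+x)^{p^n}-1,\,(1+y)^{p^n}-1)$ and $R_n=R/J_n$. Define a map of $\Lambda$-algebras
$$
\Lambda_{Q_n}\to R_n,\qquad[g]\mapsto(1+x)^{\psi_n(g)}(1+y)^{\varphi_n(g)} .
$$
Let $M_n$, $A_n$ and $\Theta_n$ be the images of $M_{Q_n}$, $u_{Q_n}^{-1}L_{Q_n}$ and $u_{Q_n}(0)^{-1}\theta_{Q_n}$. Then $M_n$ presents $C(R_n)$.

Let $W_0=\bigoplus_{v\mid p}H^0(F_v,T_v^-)$, a lattice in $W$. For $v\mid p$, the group $G_v$ acts on $R_n$ through $(\operatorname{ord}_v,t):G_v\to\mathbb Z_p^2$. The two standard generators of $\mathbb Z_p^2$ act by $(1+x)^a$ and $1+z$. Pull-back to the groups $G_v$, followed by the connecting map, gives a morphism
$$
\mathbf R\Gamma(\mathbb Z_p^2,W_0\otimes R_n)[-1]\longrightarrow C(R_n).
$$
Its source is a shifted Koszul complex on the pair $((1+x)^a-1,\,z)$.

Represent this morphism by a map of complexes of free modules. After adjusting a sign, we get linear maps $j_n,j_{f,n},j_{c,n}:W_0\to R_n^r$ such that
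$$
M_n\,j_n=((1+x)^a-1)\,j_{f,n}+z\,j_{c,n}. \tag{7}
$$
At $x=y=z=0$ the Koszul differentials vanish, and the induced maps on cohomology do not depend on $n$. After inverting $p$, the map $j_n$ induces an isomorphism of $W$ onto $\ker M_0(0)=H^1(C(E))$. The maps $j_{f,n}$ and $j_{c,n}$ induce $i_f$ and $c^{-1}i_c$, up to a common sign.

**3.1.2. The limit.** Lift all these objects to the compact ring $R$, taking the lifts of $\Theta_n$ in $O[[x,y]]$. Pass to a subsequence along which they converge, and call the limits $M$, $A$, $\Theta$, $j$, $j_f$ and $j_c$. Put $D=\det M$.

The ideals $J_n$ tend to zero. So (7) and the description at the origin remain true in the limit, and
$$
M(0,0,z)=M_0,\qquad A(0,0,z)=L,\qquad\Theta(0,0)=\theta, \tag{8}
$$
$$
A(x,y,0)=\bigl(1-(1+x)^{-a}\bigr)^e\,\Theta(x,y). \tag{9}
$$

**3.2. The leading form of $D$.**

**Proposition 3.2.1.** *There are $d_0,\dots,d_e\in O[[y]]$ such that*
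$$
D\equiv\sum_{i=0}^ed_i(y)\,x^{e-i}z^i\pmod{(x,z)^{e+1}} .
$$
*Moreover $d_0(0)\ne0$ and $d_e(0)/d_0(0)=(ac)^{-e}\mathcal L(V)$.*

*Proof.* Let $w_1,\dots,w_e$ be a basis of $W_0$. Choose $n_{e+1},\dots,n_r\in O^r$ which complete the values of the $j(w_i)$ at the origin to a basis of $E^r$. Put
$$
N=\det\bigl(j(w_1),\dots,j(w_e),n_{e+1},\dots,n_r\bigr)\in R,
$$
so that $N(0,0,0)\neq0$. By (7), $DN$ is the determinant with columns
$$
((1+x)^a-1)\,j_f(w_i)+z\,j_c(w_i)\quad(i\leqslant e),\qquad Mn_l\quad(l>e).
$$
Hence $DN\in(x,z)^e$. The order in $(x,z)$ is a valuation on $R$, and $N\notin(x,z)$. So $D\in(x,z)^e$.

The vectors $M_0(0)n_l$ form a basis of the image of $M_0(0)$ in $E^r$, and the cokernel is $H^2(C(E))$. Therefore, at $y=0$, the part of degree $e$ of $D$ is a non-zero constant multiple of
$$
\det\bigl(ax+c^{-1}z\,i_f^{-1}i_c\mid W\bigr).
$$
The coefficients of $x^e$ and $z^e$ in this determinant are $a^e$ and $c^{-e}\mathcal L(V)$. ∎

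**3.3. Non-vanishing modulo $p$.** The next statement takes the place of the hypothesis $\mu=0$.

**Proposition 3.3.1.** *One has $\overline D(0,y,z)\neq0$.*

*Proof.* Otherwise $\overline M(0,y,z)$ kills a non-zero vector $\mathbf v\in k[[y,z]]^r$. After dividing by a power of $y$, we may assume $\mathbf v(0,z)\ne0$. Then $\mathbf v(0,z)$ is a non-zero element $\sum\lambda_ib_i$ of $\ker\overline M_0=\mathrm{Sel}$.

Fix $N$. For large $n$ in our subsequence we have $M_n\equiv M$ modulo $(\varpi,x,y^2,z^N)$. So $\mathbf v$ defines a class in $H^1(C(B))$, where $B$ is as in Proposition 2.2.3 with $\varphi=\varphi_n$. This class lifts $\sum\lambda_ib_i$. It follows that $\sum_i\lambda_i\omega_{ij}(\nu)\equiv0\pmod{z^N}$ for all $j$.

Since $N$ is arbitrary, $\sum_i\lambda_i\omega_{ij}(\nu)=0$ for all $j$. This contradicts Lemma 2.2.2. ∎

**Remark 3.3.2.** Condition C3 is used only in Lemma 2.2.2, and only when $m>0$. It can therefore be dropped if $H^2(C(\Lambda))$ is a torsion module with $\mu=0$.

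## §4. Trivial zeros

**4.1. Proof of the main result.**

**Proposition 4.1.1.** *Under hypothesis a), $D$ divides $A$ in $\mathcal O[[x,z]]$. Under hypothesis b), $A$ divides $D$ in $\mathcal O[[x,z]]$.*

*Proof.* Fix $\zeta,\xi\in\mu_{p^\infty}$ with $\zeta^a\ne1$. Put $\Lambda'=O[\zeta,\xi][[z]]$, and let $\varpi'$ be a uniformizer of $O[\zeta,\xi]$. For large $n$, the character $\rho_n=\zeta^{\psi_n}\xi^{\varphi_n}$ of $\Delta_{Q_n}$ is well defined and non-exceptional.

Let $D_n^*$ and $A_n^*$ be the specializations of $\det M_n$ and $A_n$ at $(\zeta-1,\xi-1)$. They generate $\mathfrak c_{\rho_n}\Lambda'$ and $\rho_n(L_{Q_n})\Lambda'$. They converge to $D_{\zeta,\xi}$ and $A_{\zeta,\xi}$ in the compact ring $\Lambda'$.

a) Suppose $D_{\zeta,\xi}\ne0$. Then the power of $\varpi'$ dividing $D_n^*$ is bounded for large $n$. Since $\Lambda'$ is factorial, hypothesis a) gives $p^lA_n^*=U_nD_n^*$ with $U_n\in\Lambda'$ and $l$ independent of $n$. Taking a limit point of the $U_n$, we find that $D_{\zeta,\xi}$ divides $p^lA_{\zeta,\xi}$. The claim now follows from Proposition 3.3.1 and Lemma 1.3.1.

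b) By compactness, $A_{\zeta,\xi}$ divides $D_{\zeta,\xi}$ in $\Lambda'$. Suppose that $\overline A(0,y,z)=0$, and fix $\zeta$. Then $D_{\zeta,\xi}$ is divisible by a uniformizer of $O[\zeta]$ for every $\xi$. But by Proposition 3.3.1, the valuation of some coefficient of $D_{\zeta,\xi}$ tends to $0$ as the order of $\xi$ grows. Hence $\overline A(0,y,z)\ne0$, and Lemma 1.3.1 applies again. ∎

We can now prove the theorem of the introduction.

**Theorem 4.1.2.** *Assume C1–C4 and one of the hypotheses a), b). Then*
$$
L_p(s)=\mathcal L(V)\,\theta\,s^e+O(s^{e+1}).
$$

*Proof.* We regard $A$ and $D$ as power series in $x$ and $z$ over the domain $\mathcal O$. By Proposition 3.2.1, $D$ has order exactly $e$, and so does $D|_{z=0}$.

In case a) we have $A=UD$ for some $U\in\mathcal O[[x,z]]$. In case b) we have $D=UA$. Here $x^e$ divides $A|_{z=0}$ by (9), so the constant term of $U$ is non-zero.

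In both cases $A$ has order at least $e$, and its part of degree $e$ is proportional to that of $D$ over the fraction field of $\mathcal O$. Write this part as $\sum a_i(y)x^{e-i}z^i$, with $a_i\in O[[y]]$. Then
$$
a_e(y)\,d_0(y)=a_0(y)\,d_e(y). \tag{10}
$$
This is an identity in $O[[y]]$, so we may put $y=0$. By (8) and (9), $a_0(0)=a^e\theta$. Proposition 3.2.1 and (10) give
$$
a_e(0)=c^{-e}\,\mathcal L(V)\,\theta .
$$
By (8), $L=a_e(0)z^e+O(z^{e+1})$. Substituting $z=\exp(cs)-1$, we obtain (2). ∎

**4.2. Totally odd characters.** Let $F$ be totally real, and let $\eta:G_F\to O^\times$ be a totally odd character of finite order. Let $\omega$ be the Teichmüller character, and let $L_p(\eta\omega,s)$ be the Deligne–Ribet $p$-adic $L$-function. Let $e$ be the number of places $v\mid p$ with $\eta(v)=1$, and put $V=E(\eta^{-1})$. By the reciprocity law, $\mathcal L(V)$ is Gross's regulator of $p$-units.

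The formula below is the theorem of [DKV]. The new point is that it follows from [Wi].

**Corollary 4.2.1.** *If $\overline\eta$ is not a power of $\overline\omega$, then*
$$
L_p(\eta\omega,s)=\mathcal L(V)\,L(\eta,0)\prod_{v\mid p,\ \eta(v)\ne1}(1-\eta(v))\cdot s^e+O(s^{e+1}).
$$

*Proof.* Take $T=O(\eta^{-1})$ and $T_v^+=0$. Conditions C1 and C3 are clear, and C2 is the assumption on $\overline\eta$. A class in $H^1(G_S,V)$ which is unramified above $p$ is unramified everywhere, and so it vanishes by the finiteness of class numbers. This gives C4.

Let $L_Q$ be the Deligne–Ribet measure interpolating $L_p(\eta\rho^{-1}\omega,s)$, with the Euler factors at $Q$ removed. Let $\theta_Q$ be the Stickelberger element interpolating $L(\eta\rho^{-1},0)$, with the Euler factors removed at $Q$ and at the places $v\mid p$ with $\eta(v)\ne1$. Since $\overline\eta\ne\overline\omega^{\pm1}$, both are integral [DR]. The Euler factors at admissible primes are units. So these elements form a system of $p$-adic $L$-functions.

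Let $\delta\in\Lambda$ generate the product of the characteristic ideals of $H^2(F_v,T\otimes\Lambda)$ over the finite places $v\in S$ not above $p$. We have $\delta(0)\neq0$, because $H^2(F_v,V)=0$.

By global duality, $\mathfrak c_\rho$ is $\delta$ times the characteristic ideal of the corresponding twist of the $p$-ramified Iwasawa module. Wiles's theorem [Wi, Theorem 1.3] identifies the latter ideal, up to a power of $p$, with the one generated by the $p$-adic $L$-function. Thus
$$
\mathfrak c_\rho\,\Lambda_\rho[1/p]=\delta\,\rho(L_Q)\,\Lambda_\rho[1/p].
$$
Apply Theorem 4.1.2 to the system $(\delta L_Q,\ \delta(0)\theta_Q)$ and divide by $\delta$. ∎
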